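\documentclass[11pt]{article}
\usepackage[authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newtheorem*{example}{Example}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\Force}{\mathsf{Force}}
\newcommand{\Draw}{\mathsf{Draw}}

\title{Perfect Sampling for Regular Graphs of Large Girth Using\\ Partial Rejection Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that generates an exactly uniform $d$-regular graph with $n$ vertices and girth at least $g$, whenever $n\ge 2200\,g\,(d-1)^{g-2}$. For fixed $d$ this allows girth $\log_{d-1}n-O(\log\log n)$, which is asymptotically the existence bound of Erd\H{o}s and Sachs. The expected running time is $O(n(d-1)^{\lceil g/2\rceil})$, the cost of checking the girth by breadth-first search. We know of no earlier polynomial-time sampler, even an approximate one, for girth $c\log n$ with any $c>0$. The algorithm is a form of partial rejection sampling on the configuration model. It also applies to irregular degree sequences and to bipartite (Tanner) graphs.
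\end{abstract}

{\small\noindent\textbf{\textit{Keywords---}} Perfect sampling, Partial rejection sampling, Girth, Random regular graphs, Configuration model, Tanner graphs}

\section{Introduction}

The girth of a graph is the length of its shortest cycle. Regular graphs of large girth are basic objects in extremal combinatorics, and they underlie the low-density parity-check codes of \citet{Gal63}. For fixed degree $d\ge3$, \citet{ES63} proved that there are $d$-regular graphs on $n$ vertices with girth $(1-o(1))\log_{d-1}n$. Only algebraic constructions, such as that of \citet{LPS88}, are known to improve the leading constant. A random regular graph almost never has girth of this order. This paper is about the problem of sampling uniformly from the few that do.

Without the girth constraint, uniform generation is well developed; see the survey of \citet{Gre21}. Switching algorithms give perfect samples for moderate degrees \citep{MW90,GW17,AGW21}, and a recent preprint gives a polynomial-time perfect sampler for all degree sequences \citep{OAI26}. Much less is known under the constraint. Progressive edge growth \citep{HEA05} has no guarantee on its output distribution. The random greedy algorithm of \citet{LS21} reaches girth $c\log_{d-1}n$ for every $c<1$, but its output is not known to be close to uniform. \citet{BMS18} obtain asymptotically uniform samples when the girth $g$ is a constant and the number of edges, rather than the degrees, is prescribed; the average degree may be as large as $n^{\Theta(1/g^2)}$. \citet{JPPS24} sample approximately from $G(n,p)$ conditioned to be triangle-free, for $p\le c/\sqrt n$ and for $p\ge C/\sqrt n$. Finally, \citet{MWW04} count regular graphs of girth up to about $\frac12\log_{d-1}n$ asymptotically.

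Our approach is related to the way in which \citet{MK19} sample Gibbs point processes. They write the target as an easily simulated law conditioned on the absence of bad events. Using the \emph{partial rejection sampling} (PRS) of \citet{GJL19}, they then redraw only the part of a sample that the bad events implicate, and they bound the size of this part by a subcritical branching argument. Our sampler has a similar outline, with the configuration model as the easy law and short cycles as the bad events. The easy law is now not a product measure, and the bad events have no bounded range, so a new resampling step is needed. The contributions are the following.
\begin{itemize}
\item We construct a step that redraws one edge and leaves the rest of the graph exactly conditionally uniform. It removes the bias of an ordinary switching by occasionally \emph{planting} short cycles beforehand, through recursive calls.
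\item For $d\ge3$, $g\ge4$ and $n\ge2200\,g\,(d-1)^{g-2}$, we obtain a perfect sampler for $d$-regular graphs of girth at least $g$. Its expected running time is $O(n(d-1)^{\lceil g/2\rceil})$, which is $O((nd)^{3/2})$. Both $d$ and $g$ may grow with $n$. The range includes cubic graphs of girth $\log_2n-\log_2\log_2n-10$, and triangle-free graphs of degree $\sqrt n/100$.
\item The same proof covers irregular degrees and bipartite graphs. This gives perfect samplers for Tanner graphs of large girth and for regular partial Steiner triple systems of small positive density.
\end{itemize}
For fixed $d$ and girth of order $\log n$, we are not aware of an earlier sampler, exact or approximate, with a proven polynomial running time.

Several ingredients come from earlier work. Keeping the state uniform conditionally on a record of what has been exposed is the principle of the randomness recycler \citep{FH00}, and of the extensions of PRS by \citet{FVY19} and \citet{FGY22}. Our switching is the classical one, which also serves as a resampling oracle in \citet{HV20}. Lemma~\ref{lem:switch} is a count of the kind made by \citet{MWW04}, and the base case of our recursion is the rejection step of \citet{MW90}. Rare extra moves that create under-represented objects were introduced by \citet{GW17} under the name \emph{boosting}.

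Section~\ref{sec:not} fixes notation and Section~\ref{sec:model} defines the models. Section~\ref{sec:prs} recalls PRS and sets up its analogue for pairings. The sampler is given in Section~\ref{sec:alg} and its running time is bounded in Section~\ref{sec:time}. Section~\ref{sec:con} concludes.

\section{Notation}\label{sec:not}

We write $xy$ for the unordered pair $\{x,y\}$, and $F+e$ and $F-e$ for $F\cup\{e\}$ and $F\setminus\{e\}$. Graphs have labelled vertices. A sampler is \emph{perfect} if it halts almost surely and its output has exactly the target law. All constants in $O(\cdot)$ are absolute. Running times refer to a word RAM with words of length logarithmic in the number of edges, on which a uniform integer from a word-sized range is drawn in unit time. Every probability used by the algorithm is rational.

\section{Pairings and Short Cycles}\label{sec:model}

We use the configuration model of \citet{Bol80}. A vertex of prescribed degree $k\ge1$ is a \emph{cell} containing $k$ \emph{points}. There are $M$ points in all, where $M$ is even. We treat two models together. In each, every cell has a number $\kappa\ge2$ and contains at most $\kappa+1$ points.

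\medskip\noindent
\textbf{General model:} All degrees are at most $d$, where $d\ge3$, and $\kappa=d-1$ for every cell. Any two distinct points are \emph{compatible}. The target girth is $g\ge4$.

\medskip\noindent
\textbf{Bipartite model:} The cells lie on two sides, with $M/2$ points on each. On side $i$ the degrees are at most $d_i$ and $\kappa=\kappa_i=d_i-1$, where $d_1\ge d_2\ge3$. Two points are \emph{compatible} if they are on opposite sides. The target girth is an even number $g\ge6$.

\medskip
An \emph{edge} is a pair of compatible points, a \emph{matching} is a set of disjoint edges, and a \emph{pairing} is a matching that covers all points. A point is \emph{free} in a matching $F$ if $F$ does not cover it. If $|F|=j$, then each free point is compatible with exactly $\nu_j$ free points, where $\nu_j=M-2j-1$ in the general model and $\nu_j=M/2-j$ in the bipartite model. For $M\ge4$,
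\begin{equation}\label{eq:nu}
\nu_j\ge M/4\qquad\text{whenever } j\le M/4 .
\end{equation}

A \emph{cycle} of length $\ell\ge1$ is a matching $\{p_1q_1,\dots,p_\ell q_\ell\}$ such that $q_i$ and $p_{i+1}$ lie in a common cell for each $i$, where $p_{\ell+1}=p_1$, and these $\ell$ cells are distinct. Thus loops and double edges are cycles. If a cycle uses the point $z$, it has exactly one such listing with $p_1=z$. A cycle is \emph{short} if $\ell<g$. For a matching $Z$, let $\Bad(Z)$ be the union of the short cycles contained in $Z$.

Contracting the cells turns a pairing without short cycles into a simple graph of girth at least $g$ with the prescribed degrees. Each such graph arises from the same number of pairings, namely the product of the factorials of the degrees. It therefore suffices to sample a uniform pairing without short cycles.

Let $b_\ell$ be the product of $\kappa$ over the cells of a cycle of length $\ell$. That is, $b_\ell=(d-1)^\ell$ in the general model, while in the bipartite model $b_\ell=(\kappa_1\kappa_2)^{\ell/2}$ for even $\ell$ and $b_\ell=0$ for odd $\ell$. With $r=\lceil g/2\rceil-1$, put
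\[
B=\sum_{\ell=1}^{g-1}b_\ell,\qquad
R=\begin{cases}(d-1)^r&\text{in the general model},\\[2pt]
\kappa_1^{\lceil r/2\rceil}\kappa_2^{\lfloor r/2\rfloor}&\text{in the bipartite model}.\end{cases}
\]
We have $R\ge2^r\ge g/2$. In the general model $R\le B^{1/2}$. In the bipartite model $B\ge(\kappa_1\kappa_2)^r$ and $r\ge2$, so $R\le B^{2/3}$.

For the rest of the paper we assume that
\begin{equation}\label{eq:main}
M\ge1600\,gB,
\end{equation}
and we set
\[
\delta=\frac{40B}{M},\qquad\gamma=1-\delta,\qquad\eta=2g\delta,\qquad s=10R,\qquad D=\lceil\log_2M\rceil .
\]
Then $s\le10(M/6400)^{2/3}\le M^{2/3}/34$ and $D+2\le4M^{1/3}$. Hence
\begin{equation}\label{eq:par}
\eta\le\tfrac1{20},\qquad\gamma^g\ge\tfrac12,\qquad(D+2)s\le M/8,\qquad\eta^{D-1}M\le1 .
\end{equation}

\begin{lemma}\label{lem:search}
Let $Z$ be a matching, stored as an array of partners, and let $e\in Z$.
\begin{itemize}
\item[(i)] The short cycles of $Z$ through $e$ have at most $s/2$ edges in their union.
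\item[(ii)] In time $O(R)$ one can decide whether $e\in\Bad(Z)$ and, if so, find a short cycle $C(Z,e)\subseteq Z$ through $e$ that depends only on $Z$ and $e$.
\item[(iii)] In time $O(gR)$ one can list a subset of $\Bad(Z)$ that contains every short cycle of $Z$ through $e$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ and $v$ be the cells at the ends of $e$. In the multigraph of $Z-e$, list the non-backtracking walks from $u$ of length at most $r$, and those from $v$ of length at most $g-2-r\le r$. As $\kappa\ge2$, each list has at most $2R$ walks, and it can be built as a tree, in lexicographic order, in time $O(R)$. Two walks, one from each list, \emph{meet} if they end in the same cell. Together with $e$ they then form a closed walk of length less than $g$ that uses $e$ exactly once. Every short cycle through $e$ arises in this way. These cycles therefore cover at most $1+4R\le s/2$ edges, which proves (i).

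For (ii), group the walks by their last cell. If no two meet, then $e\notin\Bad(Z)$. Otherwise take the first pair found, erase the loops of the resulting walk from $u$ to $v$, and add $e$.

For (iii), note that the edges used an odd number of times by a closed walk form a multigraph with even degrees, which is a union of cycles. If the walk has length less than $g$, these edges lie in $\Bad(Z)$. For each cell at which walks meet, fix one meeting pair $(\alpha_0,\beta_0)$. For all walks $\alpha$ from $u$ and $\beta$ from $v$ that end there, list the edges used an odd number of times by the closed walks of $(\alpha,\beta_0)$ and $(\alpha_0,\beta)$. This takes time $O(gR)$ in total. Modulo $2$, the closed walk of $(\alpha,\beta)$ is the sum of those of $(\alpha,\beta_0)$, $(\alpha_0,\beta)$ and $(\alpha_0,\beta_0)$. Hence every edge of every short cycle through $e$ is listed.
\end{proof}

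\section{Partial Rejection Sampling}\label{sec:prs}

PRS samples independent variables conditioned on the absence of bad events. It starts from an unconditioned sample and collects the variables of the events that occur. It enlarges this set until the values inside it rule out every event on its boundary, redraws the set, and repeats. In \citet{MK19} the enlargement stops at empty regions of space, which shield their surroundings. There is no such shield for girth, because an exposed edge can be completed to a short cycle through almost any other point. So we keep the implicated edges \emph{frozen} and redraw them one at a time.

For a matching $F$, define
\[
\Omega(F)=\{\text{pairings }X\supseteq F:\ \Bad(X)\subseteq F\}.
\]
Our target is the uniform law on $\Omega(\varnothing)$. The algorithm maintains a pair $(F,X)$ such that $X$ is uniform on $\Omega(F)$, given $F$ and all earlier frozen sets.

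For compatible points $x,y$, the \emph{switching} $J_{xy}$ acts on a pairing $X$ as follows. If $a$ and $b$ are the partners of $x$ and $y$, it replaces the edges $xa,yb$ by $xy,ab$. If $xy\in X$, then $a=y$ and $b=x$, all four of these edges coincide, and nothing changes.

\begin{example}[A single loop]
Let $F=\{xy\}$, where $x$ and $y$ lie in one cell, and let $X$ be uniform on $\Omega(F)$. The obvious way to redraw the loop is to apply $J_{xa}$ for a random point $a$. This is biased. Suppose that $X'\in\Omega(\varnothing)$ has a cycle of length exactly $g$ through both $x$ and $y$. The only pairing that contains $xy$ and can be switched to $X'$ is $J_{xy}(X')$. That pairing has a cycle of length $g-1$, so it is not in $\Omega(F)$. Hence $X'$ is never produced. To produce it, we must sometimes create a short cycle before switching.\qed
\end{example}

This suggests a larger space. For a set $T$ of two points, free or not, define
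\[
\Omega(F;T)=\{\text{pairings }X\supseteq F:\ \text{every short cycle of $X$ lies in $F$ or uses a point of $T$}\}.
\]
Clearly $\Omega(F)\subseteq\Omega(F;T)$. The condition on cycles depends only on what remains of $X$ when the edges at $T$ are deleted, so those edges can be rewired without bias.

Call a set $S$ of edges \emph{$(F,T)$-admissible} if $F\cup S$ is a matching, $S\subseteq\Bad(F\cup S)\setminus F$, and every short cycle of $F\cup S$ lies in $F$ or uses a point of $T$. The empty set is admissible.

\begin{lemma}\label{lem:dec}
The set $\Omega(F;T)$ is the disjoint union of the sets $\Omega(F\cup S)$ over all $(F,T)$-admissible $S$. The part that contains $X$ has $S=\Bad(X)\setminus F$. Every admissible $S$ satisfies $|S|\le s$.
\end{lemma}

\begin{proof}
Let $X\in\Omega(F;T)$ and $S=\Bad(X)\setminus F$. Then $X$ and $F\cup S$ have the same short cycles, so $S$ is admissible and $X\in\Omega(F\cup S)$. Conversely, let $S$ be admissible and $X\in\Omega(F\cup S)$. Again $X$ and $F\cup S$ have the same short cycles, so $X\in\Omega(F;T)$ and $\Bad(X)\setminus F=S$. Finally, each edge of $S$ lies on a short cycle of $F\cup S$ that uses a point of $T$, and Lemma~\ref{lem:search}(i) gives $|S|\le s$.
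\end{proof}

Consider a randomized procedure whose input is a pairing in $\Omega(F)$. The \emph{weight} of an outcome is
\[
\sum_{X\in\Omega(F)}\pp(\text{the outcome occurs on input }X).
\]
For a uniform input, probabilities are proportional to weights. We call the procedure an \emph{attempt from $\Omega(F)$ to $\Omega'$ with gain $\alpha$} if it almost surely either succeeds and returns some $X'\in\Omega'$, or fails and returns a matching $F'\supseteq F$ and some $X'\in\Omega(F')$, and if the following two conditions hold.
\begin{itemize}
\item[(A1)] For every $X'\in\Omega'$, success with $X'$ has weight $\alpha$.
\item[(A2)] For every $F'$, failure with $(F',X')$ has the same weight for all $X'\in\Omega(F')$.
\end{itemize}
Condition (A2) is what makes a rejection partial. After a failure the sample is still conditionally uniform, and the only damage is a larger frozen set.

\section{Perfect Sampling for Graphs of Large Girth}\label{sec:alg}

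We construct two attempts that call each other. The first, $\Force$, inserts a prescribed edge. The second, $\Open$, passes from $\Omega(F)$ to $\Omega(F;T)$ by inserting the edges of a random admissible set. We begin by counting switchings.

\begin{lemma}\label{lem:switch}
Let $|F|\le M/4$, let $x,y$ be compatible and free in $F$, and let $X'\in\Omega(F+xy)$. Exactly $\nu_{|F|}$ pairings $X\supseteq F$ satisfy $J_{xy}(X)=X'$. All of them lie in $\Omega(F;\{x,y\})$, and the number $\beta(X')$ of them that lie in $\Omega(F)$ is at least $\gamma\nu_{|F|}$. Consequently,
\begin{equation}\label{eq:ratio}
|\Omega(F+xy)|\le\frac{|\Omega(F)|}{\gamma\,\nu_{|F|}} .
\end{equation}
\end{lemma}

\begin{proof}
The pairings in question are $X=J_{xa}(X')$, where $a$ is free in $F$ and compatible with $x$. Let $b$ be the partner of $a$ in $X'$, so that $X$ contains $xa$ and $yb$. A short cycle of $X$ that avoids $x$ and $y$ is a short cycle of $X'-xy$, and so lies in $F$. Hence $X\in\Omega(F;\{x,y\})$.

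Let $\ell^*$ be the largest $\ell<g$ with $b_\ell>0$. Call two points \emph{near} if one is reached from the other by alternately moving to another point of the same cell and moving along an edge of $X'$, with the first and last moves inside cells, and with at most $\ell^*$ moves inside cells in total. Since $\kappa\ge2$, at most $2b_{\ell^*}\le2B$ points are near a given point.

Suppose that $a\ne y$ and $X\notin\Omega(F)$. Then $X$ has a short cycle through $xa$ or through $yb$. In the first case, list it with $p_1=x$ and $q_1=a$, and let $i\ge2$ be the least index with $p_i\in\{x,y,b\}$. This index exists because $p_{\ell+1}=x$. The edges $p_2q_2,\dots,p_{i-1}q_{i-1}$ belong to $X'$. If $p_i=b$, then together with $ab$ they form a short cycle of $X'$. This is impossible, since $ab\notin F+xy$. So $a$ is near $x$ or $y$. In the second case, by symmetry, $b$ is near $x$ or $y$.

The points $a$ and $b$ determine each other. Counting also $a=y$, at most $8B+1$ choices of $a$ give $X\notin\Omega(F)$. By \eqref{eq:nu}, $8B+1\le10B\le\delta\nu_{|F|}$, which gives the bound on $\beta(X')$. Summing it over $X'$ gives \eqref{eq:ratio}.
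\end{proof}

\subsection{Drawing the cycles to be planted}

For an $(F,T)$-admissible set $S$, define
\begin{equation}\label{eq:q}
\pi_F(S)=\gamma\prod_{i=0}^{|S|-1}\frac1{\gamma\,\nu_{|F|+i}} .
\end{equation}
The next lemma shows that these numbers sum to at most one, whatever the shape of $F$, and that we can sample from them.

\begin{lemma}\label{lem:draw}
Let $|F|+s\le M/4$. There is a procedure $\Draw(F,T)$, which does not look at the current pairing, that returns each $(F,T)$-admissible set $S$ with probability $\pi_F(S)$ and otherwise returns the symbol $\bot$. Its expected running time is $O(gR)$. Moreover,
\begin{equation}\label{eq:mean}
\sum_{S\text{ admissible}}|S|\,\pi_F(S)\le\gamma\eta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Proposing one cycle.} Let $Z$ be a matching with $|Z|\le M/4$, and let $z$ be a point. A \emph{step} from a point selects each other point of its cell with probability $1/\kappa$, and aborts with the remaining probability. Choose $\ell<g$ with probability $b_\ell/B$, set $p_1=p_{\ell+1}=z$, and continue as follows.
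\begin{enumerate}
\item For $i=\ell,\ell-1,\dots,1$, obtain $q_i$ by a step from $p_{i+1}$. If $q_i$ is free in $Z$, set $j=i$ and go to stage 2. If it is not free and $i=1$, abort. Otherwise let $p_i$ be its partner in $Z$.
\item For $i=1,\dots,j-1$, let $q_i$ be the partner of $p_i$ in $Z$ if there is one. If there is none, draw $q_i$ uniformly from the points that are compatible with $p_i$ and not covered by $Z$ or by the edges already drawn. Then obtain $p_{i+1}$ by a step from $q_i$.
\item Return $C=\{p_1q_1,\dots,p_\ell q_\ell\}$ if this is the listing of a cycle and $Z\cup C$ is a matching. Otherwise abort.
\end{enumerate}
Let $C$ be a short cycle that uses $z$, such that $Z\cup C$ is a matching and $k=|C\setminus Z|\ge1$. Exactly one sequence of choices returns $C$. Indeed, its listing with $p_1=z$ is unique, and $j$ must be the largest index with $p_jq_j\notin Z$. This sequence makes one step in each cell of $C$, and these steps together have probability $1/b_\ell$. It draws a partner for each edge of $C\setminus Z$ except $p_jq_j$. Therefore
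\begin{equation}\label{eq:prop}
\pp(C\text{ is returned})=\frac1B\prod_{i=0}^{k-2}\frac1{\nu_{|Z|+i}} .
\end{equation}

\emph{Proposing a set.} Start with $Z=F$ and repeat the following round. With probability $\gamma$, stop. Otherwise choose $z\in T$ uniformly and propose a cycle $C$ as above. With $k=|C\setminus Z|$, keep it with probability
\begin{equation}\label{eq:keep}
\frac{2B}{\delta\,\gamma^k\,\nu_{|Z|+k-1}},
\end{equation}
and replace $Z$ by $Z\cup C$. If the proposal aborts or is not kept, return $\bot$.

All edges of $(Z\cup C)\setminus F$ lie on short cycles of $Z\cup C$ that use a point of $T$. So $|Z\cup C|\le|F|+s\le M/4$ by Lemma~\ref{lem:search}(i), and \eqref{eq:keep} is at most $2/5$ by \eqref{eq:nu} and \eqref{eq:par}. By \eqref{eq:prop}, a round produces and keeps $(z,C)$ with probability $\prod_{i=0}^{k-1}(\gamma\nu_{|Z|+i})^{-1}$. Hence the probability of producing a given possible sequence of pairs $(z,C)$ and then stopping is the right side of \eqref{eq:q}, with $S=Z\setminus F$ for the final $Z$.

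\emph{Removing multiplicities.} To each admissible $S$ we assign one \emph{canonical} sequence. Start with $Z=F$. While $Z\ne F\cup S$, let $e$ be the least edge of $S\setminus Z$ in lexicographic order, and let $C=C(F\cup S,e)$ be the cycle from Lemma~\ref{lem:search}(ii). By admissibility $C$ uses a point of $T$; let $z$ be the least such point. Append $(z,C)$ and replace $Z$ by $Z\cup C$. This is a possible sequence for the rounds above. When the rounds stop, $\Draw$ returns $S=Z\setminus F$ if $S$ is admissible and the sequence produced is its canonical one. Otherwise it returns $\bot$. Each admissible $S$ is thus returned with probability exactly $\pi_F(S)$.

\emph{Size and time.} The expected number of proposals is at most $\delta/\gamma$, and each adds fewer than $g$ edges. So the expected number of edges added is at most $g\delta/\gamma\le\gamma\eta$, which proves \eqref{eq:mean}. The numerator and denominator of \eqref{eq:keep} occupy $O(g)$ words, so a round takes expected time $O(g^2)=O(gR)$. The set $S$ produced is admissible if and only if none of its edges lies on a short cycle once the edges at $T$ are deleted from $F\cup S$. By Lemma~\ref{lem:search}(ii), this test and the computation of the canonical sequence take time $O(|S|R)$.
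\end{proof}

\subsection{Planting the cycles}

Call a matching $F$ \emph{$t$-small} if $|F|\le M/4-(t+2)s$. The procedures below are defined for $t$-small $F$ and take an input $X\in\Omega(F)$. In $\Force$, the points $x,y$ are compatible and free in $F$. The index $t$ limits the depth of the recursion. When an inner call fails, the calling procedure at once fails with the same pair $(F',X')$.

\begin{algo}[$\Open_t(F,T)$, for $t\ge1$]\leavevmode
\begin{enumerate}
\item Run $\Draw(F,T)$. If it returns $\bot$, fail with $(F,X)$. Otherwise let $e_1,\dots,e_k$ be the edges of the returned set $S$, in lexicographic order.
\item For $i=1,\dots,k$, replace $X$ by the result of $\Force_{t-1}(F\cup\{e_1,\dots,e_{i-1}\},e_i)$.
\item Succeed with $X$.
\end{enumerate}
\end{algo}

\begin{algo}[$\Force_t(F,xy)$]
If $t\ge1$, do the following.
\begin{enumerate}
\item Replace $X$ by the result of $\Open_t(F,\{x,y\})$.
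\item Let $a,b$ be the partners of $x,y$ in $X$. Put $X'=J_{xy}(X)$ and $F^+=F\cup\{xy,ab\}$.
\item If $X'\in\Omega(F+xy)$, succeed with $X'$. Otherwise fail with $(F^+\cup\Bad(X'),X')$.
\end{enumerate}
If $t=0$, put $X'=J_{xy}(X)$. If $X'\in\Omega(F+xy)$, succeed with $X'$ with probability $\gamma\nu_{|F|}/\beta(X')$. In all other cases fail with $(X',X')$, which freezes every edge.
\end{algo}

Since $|S|\le s$, the matchings passed to $\Force_{t-1}$ are $(t-1)$-small, so the procedures are well defined.

\begin{lemma}\label{lem:att}
$\Open_t(F,T)$ is an attempt from $\Omega(F)$ to $\Omega(F;T)$ with gain $\gamma$, and $\Force_t(F,xy)$ is an attempt from $\Omega(F)$ to $\Omega(F+xy)$ with gain $\gamma\nu_{|F|}$. Moreover, let $t\ge1$ and run $\Force_t$ on a uniform input. Given that step 2 is reached with partners $(a,b)$, the pairing $X'$ is uniform on $\Omega(F^+;\{x,a\})$.
\end{lemma}

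\begin{proof}
We use induction on $t$. In $\Force_0$, the acceptance probability is at most one by Lemma~\ref{lem:switch}. Each $X'\in\Omega(F+xy)$ comes from $\beta(X')$ inputs, which gives (A1). Condition (A2) holds because $\Omega(X')=\{X'\}$.

Let $t\ge1$ and consider $\Open_t$. Fix an admissible $S$. By the induction hypothesis, the outcome that $S$ is drawn and the first $i$ calls succeed, ending with $X$, has weight
\[
\pi_F(S)\prod_{j=0}^{i-1}\gamma\,\nu_{|F|+j}\qquad\text{for every }X\in\Omega(F\cup\{e_1,\dots,e_i\}).
\]
This does not depend on $X$, so failures of the next call satisfy (A2). So does the failure in step 1, whose probability does not depend on the input. For $i=|S|$ the weight equals $\gamma$, by \eqref{eq:q}. By Lemma~\ref{lem:dec}, each element of $\Omega(F;T)$ lies in $\Omega(F\cup S)$ for exactly one admissible $S$. This proves (A1).

Now consider $\Force_t$. Failures in step 1 satisfy (A2), and after a success in step 1 every element of $\Omega(F;\{x,y\})$ has weight $\gamma$. By Lemma~\ref{lem:switch}, each $X'\in\Omega(F+xy)$ is the image of exactly $\nu_{|F|}$ of these elements, which proves (A1).

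Fix $(a,b)$. The map $J_{xy}$ is a bijection
\[
\{X\in\Omega(F;\{x,y\}):\ xa,yb\in X\}\longrightarrow\Omega(F^+;\{x,a\}).
\]
Indeed, on both sides the requirement is that the edges away from $x,y,a,b$ include $F$ and have all their short cycles in $F$. So, for this $(a,b)$, every $X'\in\Omega(F^+;\{x,a\})$ has weight $\gamma$. This proves the last claim. By Lemma~\ref{lem:dec}, this set splits into parts $\Omega(F^+\cup S)$. All pairings in one part have the same short cycles. Hence step 3 either succeeds on the whole part, or fails on the whole part with frozen set $F^+\cup S$. Summing over $(a,b)$ gives (A2).
\end{proof}

\subsection{The sampler}

By \eqref{eq:par}, every matching with at most $M/8$ edges is $D$-small.

\begin{algo}[PRS for large girth]\label{alg:main}\leavevmode
\begin{enumerate}
\item Draw a uniform pairing $X$ and set $F\leftarrow\Bad(X)$.
\item While $0<|F|\le M/8$, perform the following \emph{iteration}.
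\begin{enumerate}
\item Choose an edge of $F$ uniformly and write it as $xy$ with $x<y$. Choose $a$ uniformly from the points that are free in $F-xy$ and compatible with $x$.
\item Run $\Open_D(F,\{x,a\})$ on $X$.
\item If it fails with $(F',X')$, set $(F,X)\leftarrow(F',X')$.
\item If it succeeds with $X'$, set $X\leftarrow J_{xa}(X')$ and then $F\leftarrow(F-xy)\cup\Bad(X)$.
\end{enumerate}
\item If $F=\varnothing$, output $X$. Otherwise return to step 1.
\end{enumerate}
\end{algo}

A \emph{run} is one pass through steps 1 and 2. Let $(F_i,X_i)$ be the state after $i$ iterations of a run.

\begin{theorem}\label{thm:correct}
Given $F_0,\dots,F_i$, the pairing $X_i$ is uniform on $\Omega(F_i)$. In particular, the output of Algorithm~\ref{alg:main} is uniform on $\Omega(\varnothing)$.
\end{theorem}

\begin{proof}
Any possible value $F$ of $F_0$ is a union of short cycles. The pairings with $\Bad(X)=F$ are then exactly the elements of $\Omega(F)$, which settles $i=0$.

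For the inductive step, let $X$ be uniform on $\Omega(F)$ and fix the edge $xy$. It suffices to show that, for each $F'$, the iteration ends in $(F',X')$ with the same weight for all $X'\in\Omega(F')$. For case (c) this follows from (A2), averaged over $a$. For case (d), fix $a$. The map $J_{xa}$ is a bijection
\[
\Omega(F;\{x,a\})\longrightarrow\{X\in\Omega(F-xy;\{x,y\}):\ xa\in X\},
\]
with inverse $J_{xy}$. Indeed, it replaces $xy,ab$ by $xa,yb$, and on both sides the requirement is that the other edges include $F-xy$ and have all their short cycles in $F-xy$. As $a$ varies, the sets on the right partition $\Omega(F-xy;\{x,y\})$. By Lemma~\ref{lem:att}, it follows that
\begin{equation}\label{eq:thaw}
\text{case (d) produces each element of }\Omega(F-xy;\{x,y\})\text{ with weight }\gamma/\nu_{|F|-1}.
\end{equation}
By Lemma~\ref{lem:dec}, the elements that lead to a given new frozen set $F'$ form exactly $\Omega(F')$, if there are any. This completes the induction.

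Whether a run stops, and whether it produces an output, depends only on the frozen sets. The last assertion follows.
\end{proof}

\section{Running Time Analysis}\label{sec:time}

An iteration usually removes one edge from $F$. We show that on average it adds much less than one edge, so that the frozen set dies out like a subcritical branching process.

\begin{lemma}\label{lem:few}
Let $|F|+s\le M/4$, and let $X$ be uniform on a non-empty set $\Omega(F;T)$. Then $\ee|\Bad(X)\setminus F|\le\eta$.
\end{lemma}

\begin{proof}
Let $S$ be admissible. Applying \eqref{eq:ratio} once for each edge of $S$ gives
\[
|\Omega(F\cup S)|\le\frac{\pi_F(S)}{\gamma}\,|\Omega(F)|\le\frac{\pi_F(S)}{\gamma}\,|\Omega(F;T)|.
\]
By Lemma~\ref{lem:dec}, this says that $\pp(\Bad(X)\setminus F=S)\le\pi_F(S)/\gamma$. Now use \eqref{eq:mean}.
\end{proof}

\begin{theorem}\label{thm:time}
In either model, suppose that $M\ge1600\,gB$. Then Algorithm~\ref{alg:main} is a perfect sampler for the uniform law on graphs with the prescribed degrees and girth at least $g$. Furthermore,
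\begin{itemize}
\item[(i)] the expected number of iterations is at most $8B$,
\item[(ii)] the expected running time is $O(MR)$, and
\item[(iii)] in expectation, at most $24B$ edges of the first pairing drawn are missing from the output.
\end{itemize}
\end{theorem}

\begin{proof}
Define the \emph{loss} of an attempt from $\Omega(F)$ to be $|F'\setminus F|$ if it fails with frozen set $F'$, and $0$ if it succeeds. Let $\lambda_t$ be the largest expected loss of $\Force_t(F,xy)$ on a uniform input, over all $t$-small $F$ with $\Omega(F)\neq\varnothing$ and all $xy$. Trivially $\lambda_0\le M$.

Run $\Open_t$ on a uniform input. Given $S$ and the success of the earlier calls, each call to $\Force_{t-1}$ has a uniform input, by (A1). The loss of $\Open_t$ is at most $|S|$ plus the sum of the losses of these calls. By \eqref{eq:mean}, its expectation is at most $\eta(1+\lambda_{t-1})$.

A failure in step 3 of $\Force_t$ has loss at most $2+|\Bad(X')\setminus F^+|$. Since $|F^+|+s\le M/4$, Lemma~\ref{lem:few} and the last claim of Lemma~\ref{lem:att} bound the expectation of this quantity by $2+\eta$. Therefore
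\[
\lambda_t\le\eta(1+\lambda_{t-1})+2+\eta .
\]
As $\eta\le1/20$, induction gives $\lambda_t\le3+\eta^tM$. By \eqref{eq:par}, $\lambda_{D-1}\le4$, so the expected loss of $\Open_D$ is at most $5\eta$.

Now condition on $F_0,\dots,F_i$, with $F=F_i$ satisfying $0<|F|\le M/8$. By Theorem~\ref{thm:correct}, the next iteration has a uniform input. For every choice of $xy$ and $a$, the call to $\Open_D$ succeeds with probability
\[
\gamma\,\frac{|\Omega(F;\{x,a\})|}{|\Omega(F)|}\ge\gamma\ge1-\eta .
\]
Given $xy$ and success, the new pairing is uniform on $\Omega(F-xy;\{x,y\})$ by \eqref{eq:thaw}. By Lemma~\ref{lem:few}, the new frozen set then has expected size at most $|F|-1+\eta$. Combining the two cases,
\begin{equation}\label{eq:drift}
\ee\big[\,|F_{i+1}|-|F_i|\ \big|\ F_0,\dots,F_i\big]\le5\eta-(1-\eta)^2\le7\eta-1\le-\tfrac12 .
\end{equation}

Next we bound the initial frozen set. A short cycle of length $k$ lies in a uniform pairing with probability $\prod_{i=0}^{k-1}\nu_i^{-1}$. By \eqref{eq:nu}, this is at most $4B/M$ times its probability in \eqref{eq:prop} with $Z=\varnothing$. The probabilities in \eqref{eq:prop} sum to at most one over the cycles that use a given point. So each point lies on a short cycle with probability at most $4B/M$, and $\ee|F_0|\le2B$.

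Let $\sigma$ be the number of iterations of a run. By \eqref{eq:drift}, $|F_{i\wedge\sigma}|+\frac12(i\wedge\sigma)$ is a non-negative supermartingale. Hence $\ee\sigma\le4B$ and $\ee|F_\sigma|\le2B$. By Markov's inequality, the run ends without output with probability at most $16B/M\le1/2$. The runs are independent and identically distributed, so the algorithm halts almost surely, after at most two runs on average. With Theorem~\ref{thm:correct} and Wald's identity, this proves the first assertion and (i).

For (ii), store $X$ as an array of partners and $F$ as an indexed list, so that changing, freezing or unfreezing an edge takes constant time. In $\Force$ and in step 2(d), every short cycle that avoids the two edges created by the switching is already frozen. So the new bad edges are found, and the membership test in $\Force$ is decided, by two applications of Lemma~\ref{lem:search}(iii). In $\Force_0$, a pairing $J_{xa}(X')$ lies in $\Omega(F)$ if and only if its edges at $x$ and $y$ lie on no short cycle. So $\beta(X')$ is computed in time $O(MR)$ by Lemma~\ref{lem:search}(ii).

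Let $\tau_t$ be the largest expected running time of $\Force_t$ on a uniform input. By Lemma~\ref{lem:draw} and the argument used for $\lambda_t$, there is an absolute constant $c$ with
\[
\tau_0\le cMR,\qquad\tau_t\le cgR+\eta\,\tau_{t-1}.
\]
By \eqref{eq:par}, $\tau_{D-1}=O(gR)$. Thus an iteration takes expected time $O(gR)$, given the earlier frozen sets. Step 1 takes time $O(MR)$ by Lemma~\ref{lem:search}(ii). The total expected time is $O(MR+BgR)$, which is $O(MR)$ by \eqref{eq:main}.

For (iii), the same recursion shows that an iteration makes at most $1+\eta+\eta^2+\dots\le2$ switchings on average. Each removes at most two edges, so the first run removes at most $16B$ edges on average. A second run is needed with probability at most $16B/M$, and a pairing has $M/2$ edges. This adds at most $8B$.
\end{proof}

\begin{corollary}\label{cor:reg}
Let $n>d\ge3$ with $nd$ even, and let $g\ge4$. If
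\[
n\ge2200\,g\,(d-1)^{g-2},
\]
then a uniform $d$-regular graph on $n$ vertices with girth at least $g$ can be generated in expected time $O(n(d-1)^{\lceil g/2\rceil})$, which is $O((nd)^{3/2})$. The condition holds whenever
\[
g\le\log_{d-1}n-\log_{d-1}\log_{d-1}n-10 .
\]
\end{corollary}

\begin{proof}
Here $M=nd$ and $B\le(d-1)^g/(d-2)\le\frac43\,d\,(d-1)^{g-2}$, so \eqref{eq:main} holds. The time bounds follow from $R=(d-1)^{\lceil g/2\rceil-1}\le\sqrt M$. For the last claim, put $L=\log_{d-1}n>1$. Then $g\le L$ and $(d-1)^{g-2}\le n/(2^{12}L)$.
\end{proof}

\begin{corollary}\label{cor:bip}
Let $d_1\ge d_2\ge3$ both divide $m$, and let $g\ge6$ be even. If
\[
m\ge1100\,g\,\big((d_1-1)(d_2-1)\big)^{g/2-1},
\]
then a uniform $(d_1,d_2)$-biregular bipartite graph with $m$ edges and girth at least $g$ can be generated in expected time $O(mR)$. In particular, if $3\le d\le n/26400$ and $3$ divides $nd$, then a uniform partial Steiner triple system on $n$ elements, each in exactly $d$ triples, can be generated in expected time $O(nd^2)$.
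\end{corollary}

\begin{proof}
Here $M=2m$ and $B\le\frac43(\kappa_1\kappa_2)^{g/2-1}$, so \eqref{eq:main} holds. For the second claim take $(d_1,d_2,g,m)=(d,3,6,nd)$. The graphs in question are the incidence graphs of systems in which no two triples share two elements. Each system arises from exactly $(nd/3)!$ of them.
\end{proof}

\subsection{Comparison with existing methods}

\textbf{Naive rejection:} \citet{MWW04} proved that if $(d-1)^{2g-3}=o(n)$, then a uniform $d$-regular graph has girth at least $g$ with probability
\[
\exp\Big(-\sum_{\ell=3}^{g-1}\frac{(d-1)^\ell}{2\ell}+o(1)\Big).
\]
The probability is non-increasing in $g$. So for fixed $d$ and $g\ge c\log n$, drawing regular graphs until one has girth at least $g$ takes $\exp(n^{\Omega(1)})$ trials on average. Throughout its range, Corollary~\ref{cor:reg} gives time $O(n^{3/2})$ for fixed $d$.

\medskip\noindent
\textbf{Switching with restarts:} The algorithms of \citet{MW90}, \citet{GW17} and \citet{AGW21} discard the whole graph after any rejection. A direct adaptation to girth would make about $B/g$ switchings, each with a rejection probability of order $B/M$. One would therefore expect it to stop working near $g=\frac12\log_{d-1}n$. This is a heuristic comparison and not a lower bound. In Algorithm~\ref{alg:main}, a rejection only enlarges the frozen set, so many rejections can be tolerated.

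\medskip\noindent
\textbf{Sampling under the local lemma:} For independent variables, \citet{LWYZZ26} give a perfect sampler when $4\mathrm{e}p(\Delta+1)^2\le1$, where $p$ bounds the probability of a bad event and $\Delta$ is the dependency degree. \citet{HQS24} treat random permutations under conditions with higher powers of $\Delta$. For fixed $d$ and $\ell$, a cycle of length $\ell$ has probability of order $M^{-\ell}$ and shares a point with order $M^{\ell-1}$ other cycles of that length. So $p\Delta^2$ is unbounded already for triangles, and conditions of this type do not cover our setting.

\section{Conclusion}\label{sec:con}

We have shown that graphs with prescribed degrees and large girth can be sampled exactly, by freezing the short cycles of a random pairing and redrawing their edges one at a time. For regular graphs of fixed degree, the method reaches the Erd\H{o}s--Sachs bound up to an additive $O(\log\log n)$ in the girth. For fixed girth, it reaches degrees of order $n^{1/(g-2)}$, at which a positive fraction of the edges of a random regular graph lie on short cycles.

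The constants have not been optimized, and we report no simulations. The factor $g$ in \eqref{eq:main} arises because a short cycle is planted and frozen edge by edge, and we do not know whether it can be removed. Our results say nothing about girth $c\log_{d-1}n$ with $c>1$, where even existence is known only from algebraic constructions.

\end{document}
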